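\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\def\P{{\mathbb P}}
\def\bP{{\mathbf P}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cU{{\mathcal U}}

\begin{document}

\title[Exterior powers and complete intersections]{Positivity of exterior powers of the tangent bundle and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective $n$-fold such that $\bigwedge^rT_X$ is ample, or merely strictly nef, with $2\le r<n$. Every rational curve on $X$ then has anticanonical degree at least $n+2-r$. For $n\ge 7(r-1)$, we prove that curves of this degree cover $X$ if and only if $X$ is a complete intersection in a projective space of multidegree $(d_1,\dots,d_e)$ with $\sum(d_i-1)=r-1$. This continues the characterizations of projective spaces by Mori and of quadrics by Cho and Sato to all exterior powers. It follows from a characterization of complete intersections by the splitting types of $T_X$ on one family of rational curves. No embedding and no divisibility of $K_X$ is assumed: the ambient projective space is constructed from the curves.
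\end{abstract}

\maketitle

\section{Introduction}

Among smooth projective curves, the projective line is singled out by the positivity of its tangent bundle. In higher dimension, the exterior powers of the tangent bundle give a scale of positivity conditions, running from the ampleness of $T_X$ to the Fano condition. The first two steps of this scale were settled by S.~Mori, in his solution of the Hartshorne conjecture, and by K.~Cho and E.~Sato. Later D.~Li, W.~Ou and X.~Yang weakened ampleness to strict nefness:

\begin{theorem}[{\cite{Mo,CS,LOY}}]\label{thm:known}
Let $X$ be a smooth projective variety of dimension $n\ge3$.
\begin{enumerate}
\item If $T_X$ is strictly nef, then $X\cong\P^n$.
\item If $\bigwedge^2T_X$ is strictly nef, then $X$ is $\P^n$ or a quadric.
\end{enumerate}
\end{theorem}

The corresponding nefness conditions were first studied by F.~Campana and T.~Peternell \cite{CP91,CP92}. A proof of their conjecture that Fano varieties with nef tangent bundle are homogeneous has recently been given by T.~Jiang and J.~Li \cite{JL}. K.~Watanabe \cite{Wa1,Wa2} reduced the study of varieties with nef $\bigwedge^rT_X$, $r<n$, to the Fano case, and described the extremal contractions for $r=2$. C.~Gachet \cite{Ga} classified the varieties of Picard number at least two with strictly nef $\bigwedge^3T_X$ or $\bigwedge^4T_X$.

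For $r\ge2$, these structure theorems leave unidentified a class of Fano varieties of Picard number one whose rational curves have large degree. If $\bigwedge^rT_X$ is strictly nef, then every rational curve $C\subset X$ satisfies
\begin{equation}\label{eq:bound}
-K_X\cdot C\ \ge\ n+2-r .
\end{equation}
As Gachet points out, already for $r=3$ it is unclear how to use the positivity beyond this inequality.

Our aim is to determine, for every $r$, the varieties on which a covering family of curves attains the bound \eqref{eq:bound}, as soon as $n$ exceeds a linear function of $r$. For $r=1$ and $r=2$ they are $\P^n$ and the quadric. The first result is the following:

\begin{theorem}\label{MT}
Let $r\ge2$, and let $X$ be a smooth projective variety of dimension $n\ge7(r-1)$. Then the following are equivalent:
\begin{enumerate}
\item $\bigwedge^rT_X$ is ample, and $X$ is covered by rational curves of anticanonical degree $n+2-r$.
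\item $\bigwedge^rT_X$ is strictly nef, and $X$ is covered by rational curves of anticanonical degree $n+2-r$.
\item $X$ is isomorphic to a complete intersection in $\P^{n+e}$ of multidegree $(d_1,\dots,d_e)$ with $\sum(d_i-1)=r-1$.
\end{enumerate}
\end{theorem}

Call a rational curve on $X$, with normalization $f\colon\P^1\to X$, \emph{line-like} if
$$
f^*T_X\cong\cO(2)\oplus\cO(a_2)\oplus\dots\oplus\cO(a_n)\qquad\text{with all }a_i\le1 .
$$
The $a_i$ may be negative. Every line on a smooth subvariety of a projective space is line-like. Our second result is a converse, and Theorem~\ref{MT} is deduced from it:

\begin{theorem}\label{MT2}
Let $X$ be a smooth Fano variety of dimension $n$ and pseudoindex $n+1-c$, where $c\ge1$ and $n\ge7c$. Assume that $X$ has a covering family of rational curves of anticanonical degree $n+1-c$ all of whose members are line-like. Then $X$ embeds in a projective space as a complete intersection of multidegree $(d_1,\dots,d_e)$ with $\sum(d_i-1)=c$, and the members of the family become lines.
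\end{theorem}

Fano $n$-folds of pseudoindex $n+1$ and $n$ are projective spaces and quadrics \cite{CMSB,Mi,DH}. For $c\ge2$ the pseudoindex alone does not suffice, and the assumption on the splitting type cannot be restricted to general members (Example~\ref{ex:double}).

Theorem~\ref{MT2} also gives a numerical criterion for very ampleness. We write $J^1(H)$ for the bundle of first order jets of a line bundle $H$.

\begin{corollary}\label{cor:index}
Let $X$ be a smooth projective $n$-fold with $-K_X=(n+1-c)H$ for an ample line bundle $H$, where $c\ge1$ and $n\ge7c$. Then the following are equivalent:
\begin{enumerate}
\item $\bigwedge^{c+1}T_X$ is ample.
\item $J^1(H)$ is nef on every rational curve of $H$-degree one.
\item $H$ is very ample.
\item $H$ embeds $X$ as a complete intersection.
\end{enumerate}
\end{corollary}

Conditions (3) and (4) connect our subject with Hartshorne's conjecture on complete intersections. P.~Ionescu and F.~Russo \cite{IR} proposed that (3) implies (4) for $n\ge3c+2$, and proved it for varieties cut out by quadrics. For embedded varieties of small degree, see \cite{BV,Deg}. The main point of the present paper is to produce an embedding at all. At the outset we know neither a line bundle of degree one on the curves nor any sections of such a bundle.

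Here is the idea. If $X$ lies in $\P^m$, its embedded tangent spaces form a $\P^n$-bundle $Y\to X$ with a map $Y\to\P^m$. The bundle $Y$ is intrinsic, being the projectivization of the Atiyah extension. We lift the line-like curves to $Y$, show that the lifts span an extremal ray, and prove that the target of its contraction is a projective space. Minimal sections over rational curves and their quotients are used in this manner in \cite{AW,Wa1}, and we rely on the Hwang--Mok theory of minimal rational tangents \cite{Hw}. In the last step we split the normal bundle. That step follows the approach to Fano bundles in \cite{APW,MOS}, uses Riemann--Roch on the family of lines as in \cite{AC}, and ends with a criterion going back to G.~Faltings \cite{Fa}.

We do not expect the constant $7$ to be optimal, but a bound linear in $r$ is necessary (Example~\ref{ex:grass}). We do not classify the varieties for which \eqref{eq:bound} is strict on covering families, and the analogue of Theorem~\ref{MT} for nef exterior powers is left as Problem~\ref{prob}.

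\section{Preliminaries}

\subsection{Notation and Conventions}
The ground field is $\C$, and varieties are irreducible. Our general references are \cite{Ko,KM,La}.
\begin{itemize}
\item For a vector bundle $E$ on a smooth variety $X$, we write $\pi\colon\bP(E)\to X$ for the bundle of one-dimensional \emph{subspaces}. The tautological class $\xi$ is that of the dual of the universal subbundle. Thus $\pi_*\cO(k\xi)=S^kE^\vee$ for $k\geq 0$, and
\begin{equation}\label{eq:canonical}
-K_{\bP(E)}=(\operatorname{rank}E)\,\xi+\pi^*(c_1(E)-K_X).
\end{equation}
\item A vector bundle $G$ is ample, nef or strictly nef if the tautological class on $\bP(G^\vee)$ is so. A class is strictly nef if it is positive on every curve.
\item The \emph{degree} of a curve on $X$ is its anticanonical degree, unless stated otherwise. The \emph{pseudoindex} of a Fano variety is the least degree of a rational curve. The Picard number of $X$ is $\rho_X$.
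\item Pull-backs of divisor classes are often written without the pull-back symbol.
\end{itemize}
We use freely that a smooth Fano variety is rationally connected and simply connected, and that linear and numerical equivalence of divisors agree on it.

\subsection{Properties of nef vector bundles}

\begin{proposition}\label{prop:nef}
Let $G$ be a nef vector bundle of rank $e\ge2$ on a smooth projective variety $X$.
\begin{enumerate}
\item A nonzero homomorphism $G\to\cO_X$ is surjective, and its kernel is nef.
\item If $A$ is an ample line bundle, then $H^i(X,\omega_X\otimes\bigwedge^{e-1}G\otimes A)=0$ for $i\ge2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), see \cite[Proposition~1.2]{CP91}. For (2), take a finite surjection $\nu\colon X'\to X$ with $X'$ smooth and $\nu^*A\cong A'^{\otimes(e-1)}$ \cite[Theorem~4.1.10]{La}. Then $G'=\nu^*G\otimes A'$ is ample. Le Potier's theorem \cite[Theorem~7.3.5]{La} gives $H^i(X',\omega_{X'}\otimes\bigwedge^{e-1}G')=0$ for $i\ge2$, and $\omega_X$ is a direct summand of $\nu_*\omega_{X'}$.
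\end{proof}

\subsection{Extremal contractions}

\begin{proposition}\label{prop:contr}
Let $\varphi\colon Y\to Z$ be a surjective morphism with connected fibers from a smooth Fano variety to a normal projective variety.
\begin{enumerate}
\item If $\varphi$ contracts an extremal ray of length $\ell$, then every irreducible component of a nontrivial fiber has dimension at least $\ell-1$.
\item A line bundle on $Y$ which is numerically equivalent to the pull-back of an ample $\Q$-divisor is the pull-back of a line bundle on $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from the Ionescu--Wi\'sniewski inequality \cite[Theorem~1.1]{Wi}. In (2), all large powers of the line bundle are globally generated by the base point free theorem \cite[Theorem~3.3]{KM}. They therefore descend to $Z$, and we take the quotient of two consecutive powers.
\end{proof}

\subsection{Families of rational curves}
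A \emph{family of rational curves} $\cM$ on $X$ is an irreducible component of the space of rational curves. It is \emph{unsplit} if it is proper. We write $\operatorname{Locus}(\cM_x)$ for the union of its members through $x$.

\begin{theorem}[{\cite[II.4.21, II.5, IV.2.6, IV.3.13.3, IV.4.16]{Ko}}]\label{thm:curves}
Let $X$ be a smooth projective variety.
\begin{enumerate}
\item Let $\cM$ be an unsplit family of degree $d$. Only finitely many members pass through two given distinct points. If $\operatorname{Locus}(\cM_x)$ is nonempty, it has dimension at least $d-1$, and every curve in it is numerically proportional to the members of $\cM$.
\item Suppose that $X$ is covered by numerically equivalent irreducible rational curves with a proper, possibly reducible, parameter space. Call two points equivalent if a chain of these curves joins them. Then there are a dense open set $X^0\subset X$ and a proper morphism $X^0\to Z^0$ whose fibers are equivalence classes. Every curve in such a fiber is numerically proportional to the given curves.
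\item If $X$ is rationally connected, then $N_1(X)$ is spanned by rational curves.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Proposition~1.4, Theorem~2.5]{Hw}}]\label{thm:hwang}
Let $X$ be a smooth Fano $n$-fold with $\rho_X=1$, and fix a covering family of rational curves of minimal degree. For general $x\in X$, assume that the set $\mathcal C_x\subset\bP(T_{X,x})$ of tangent directions of its members is smooth and irreducible of dimension $p\ge(n-1)/2$. Then $\mathcal C_x$ spans $\bP(T_{X,x})$. If $f$ is a member with $f(o)=x$ and $f^*T_X\cong\cO(2)\oplus\cO(1)^{p}\oplus\cO^{n-1-p}$, then the affine tangent space of $\mathcal C_x$ at its direction is the fiber of $\cO(2)\oplus\cO(1)^p$ at $o$.
\end{theorem}

\subsection{Subvarieties of small codimension}

\begin{theorem}\label{thm:proj}
Let $V$ be a projective variety of dimension $d\ge1$.
\begin{enumerate}
\item {\rm(\cite{FH})} If $V\to\P^m\times\P^m$ is finite and $d>m$, then the preimage of the diagonal is nonempty and connected.
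\item {\rm(\cite{FH})} If $2d>m$, every unramified morphism $V\to\P^m$ is an embedding.
\end{enumerate}
Assume now that $V\subset\P^m$ is smooth, with ideal sheaf $I$.
\begin{enumerate}
\item[(3)] {\rm(\cite{FH,Za})} If $V$ spans $\P^m$, $2d\ge m$ and $3d>2(m-2)$, then the embedded tangent spaces of $V$ cover $\P^m$.
\item[(4)] {\rm(Barth, \cite[Theorem~3.2.1]{La})} The map $H^i(\P^m,\C)\to H^i(V,\C)$ is bijective for $i\le2d-m$.
\item[(5)] {\rm(\cite[Theorem~3.3]{HM})} For every $k$, the map
$$H^0(\P^m,\cO(k))\to\varprojlim_jH^0(\P^m,(\cO/I^j)(k))$$
is bijective.
\end{enumerate}
\end{theorem}

In (3), Zak's theorem on linear normality says that the secant variety is $\P^m$, and the tangent and secant varieties coincide by \cite{FH}. In (5), the cited theorem makes a formal section rational. Its polar divisor misses $V$, and so is empty.

\section{Properties of line-like families}

\subsection{Basic properties}
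The inequality in the first lemma is known \cite{LOY,Ga}. We need its equality case.

\begin{lemma}\label{lem:degree}
Let $X$ be a smooth projective $n$-fold with strictly nef $\bigwedge^rT_X$, where $r\le n-2$. Then every rational curve has degree at least $n+2-r$, and those of degree $n+2-r$ are line-like.
\end{lemma}

\begin{proof}
Write $f^*T_X\cong\bigoplus\cO(a_i)$ with $a_1\ge\dots\ge a_n$. The differential of $f$ shows that $a_1\ge2$. Strict nefness gives $a_{n-r+1}+\dots+a_n\ge1$, and in particular $a_{n-r+1}\ge1$. Hence $\sum a_i\ge2+(n-r-1)+1$. Equality forces $a_1=2$ and $a_2=1$.
\end{proof}

\begin{lemma}\label{lem:rho}
Let $X$ be a smooth rationally connected projective $n$-fold, and let $\iota>n/2+1$. Assume that all rational curves have degree at least $\iota$, and that those of degree $\iota$ cover $X$. Then $X$ is a Fano variety with $\rho_X=1$.
\end{lemma}

\begin{proof}
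There is a dominating family $\cM$ of degree $\iota$. It is unsplit by the minimality of its degree, and hence covering. Let $D$ be a divisor of degree zero on $\cM$. Suppose that $D$ has nonzero degree on some rational curve, and choose such a curve of least anticanonical degree. A family $\cN$ containing it is unsplit, since any degeneration would contain a curve of smaller degree with the same property.

Take a point $x$ on a member of $\cN$. All irreducible components of $\operatorname{Locus}(\cM_x)$ and $\operatorname{Locus}(\cN_x)$ pass through $x$, and $2(\iota-1)>n$. So the two loci have a curve in common. By Theorem~\ref{thm:curves}(1), $\cM$ and $\cN$ are then numerically proportional, a contradiction. Thus $D\equiv0$ by Theorem~\ref{thm:curves}(3). It follows that $\rho_X=1$ and that $-K_X$ is ample.
\end{proof}

\emph{From here to the end of Subsection~\ref{subsec:split}, $X$ is as in Theorem~\ref{MT2}.} We put
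$$
\iota=n+1-c,\qquad H=-K_X/\iota .
$$
For now $H$ is only a $\Q$-divisor class. By Lemma~\ref{lem:rho}, $\rho_X=1$.

Since $\iota$ is the pseudoindex, an unmarked stable map of genus zero and degree $\iota$ has source $\P^1$ and is birational onto its image. Such maps have no automorphisms, so they form a projective fine moduli scheme \cite{FP}. We regard the given family $\cM$ as an irreducible component of this scheme with its reduced structure, and we do \emph{not} normalize it.

Let $\cU\to\cM$ be the universal $\P^1$-bundle and $q\colon\cU\to X$ the evaluation. A point of $\cU$ is a pair $u=(f,o)$ with $f\in\cM$ and $o\in\P^1$. We write $\cU_x=q^{-1}(x)$ and record three facts.
\begin{itemize}
\item A general member is free, so $\dim\cU=n+\iota-2$. Hence, for \emph{every} $x$, all irreducible components of $\cU_x$ have dimension at least $n-1-c$.
\item By Theorem~\ref{thm:curves}(1), the curves in an irreducible closed set $B\subset\cU_x$ sweep out a subvariety of dimension $\dim B+1$.
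\item Any two points of $X$ are joined by a chain of members of $\cM$. Otherwise Theorem~\ref{thm:curves}(2) would give a nonzero effective divisor of degree zero on $\cM$, whereas $\rho_X=1$.
\end{itemize}

\subsection{The tangent morphism}
For $f\in\cM$, the differential $T_{\P^1}\to f^*T_X$ is the inclusion of the summand $\cO(2)$. So $f$ is an immersion, and all summands of its normal bundle $N_f$ have degree at most one. Taking tangent directions defines a morphism
$$
\tau\colon\cU\to\bP(T_X).
$$
The kernel of its differential at $(f,o)$ is contained in $H^0(N_f(-2o))=0$. Thus $\tau$ is unramified, and in particular finite.

\begin{proposition}\label{prop:tangent}
The morphism $\tau$ is injective, and $q$ has connected fibers.
\end{proposition}

\begin{proof}
Put $R=\cU\times_{\bP(T_X)}\cU$. As $\tau$ is unramified, the diagonal is open and closed in $R$. Let $R'$ be its complement.

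Let $B_1,B_2$ be irreducible components of a fiber $\cU_x$, possibly equal. Since $2(n-1-c)>n-1$, the set $R\cap(B_1\times B_2)$ is nonempty and connected by Theorem~\ref{thm:proj}(1). Therefore
\begin{itemize}
\item[$(*)$] $R\cap(B_1\times B_2)$ lies in the diagonal if $B_1\cap B_2\ne\emptyset$, and in $R'$ otherwise.
\end{itemize}
Suppose that $B_2$ meets two components $B_1$ and $B_3$. The three sets $\tau(B_i)\subset\P^{n-1}$ have codimension at most $c$, and $3c\le n-1$, so they have a common point. By $(*)$, its preimages in the three $B_i$ coincide, and so $B_1$ meets $B_3$. Consequently two irreducible components of $\cU_x$ meet exactly when they lie in the same connected component.

Let $\cU\to X'\to X$ be the Stein factorization of $q$. By what we have shown, the image of $R'$ in $X'\times_XX'$ is precisely the complement of the diagonal. This image is closed, since $R'$ is proper. Hence $X'\to X$ is locally injective in the classical topology. It is also open, being a finite surjection from a variety to a smooth variety. So it is a topological covering, and it is bijective because $X$ is simply connected. Thus the fibers of $q$ are connected and $R'=\emptyset$.
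\end{proof}

\begin{corollary}\label{cor:vmrt}
For general $x\in X$, the morphism $\tau$ embeds $\cU_x$ as a smooth variety $\mathcal C_x\subset\bP(T_{X,x})$ of dimension $n-1-c$. It spans $\bP(T_{X,x})$, and its embedded tangent spaces cover $\bP(T_{X,x})$.
\end{corollary}

\begin{proof}
All members through $x$ are free, so $\cU_x$ is smooth of dimension $\iota-2$. Apply Proposition~\ref{prop:tangent}, Theorem~\ref{thm:hwang} and Theorem~\ref{thm:proj}(3).
\end{proof}

\subsection{Families of minimal sections}
Let
$$
0\to\cO_X\to E\to T_X\to0
$$
be the Atiyah extension of an ample line bundle. As $\rho_X=1$, another choice only rescales the extension class. For $f\in\cM$, the preimage of $T_{\P^1}$ in $f^*E$ is the Atiyah extension of a line bundle of positive degree on $\P^1$, which is $\cO(1)^2$. Since $\operatorname{Ext}^1(N_f,\cO(1))=0$, we get
\begin{equation}\label{eq:split}
f^*E\cong\cO(1)^2\oplus N_f .
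\end{equation}
All summands have degree at most one. For $u=(f,o)\in\cU_x$, let $E_u^+\subset E_x$ be the fiber at $o$ of the sum of the summands $\cO(1)$. It is the preimage of the fiber of the ample part of $f^*T_X$.

Put $Y=\bP(E)$, with projection $\pi\colon Y\to X$ and tautological class $\xi$, and set
$$
\zeta=\xi+H .
$$
For $y\in Y$ we define
$$
\cU_y=\{u\in\cU_{\pi(y)}\mid y\subset E_u^+\}.
$$
If $(f,o)\in\cU_y$, then $y$ is the fiber at $o$ of a unique subbundle $\cO(1)\subset f^*E$. This subbundle gives a lift $f_y\colon\P^1\to Y$ of $f$ with $f_y(o)=y$. We call these curves \emph{lifted lines}. On each of them $H$ has degree one and $\zeta$ has degree zero.

The lifted lines form a proper family. Indeed, a stable limit consists of a lift of some $f\in\cM$ together with curves in fibers of $\pi$, and its total $\xi$-degree is $-1$. By \eqref{eq:split} the lift has $\xi$-degree at least $-1$, so there are no other components.

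\begin{lemma}\label{lem:polar}
Let $y\in Y$ and $x=\pi(y)$.
\begin{enumerate}
\item $\cU_y$ is the zero set of a section of a vector bundle of rank $c$ on $\cU_x$.
\item $\cU_y$ is nonempty, and its irreducible components have dimension at least $n-1-2c$.
\item $\cU_y$ meets every closed subset of $\cU_x$ of dimension at least $2c$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $u=(f,o)$ we have $H^0(f^*E(-2o))=0$ by \eqref{eq:split}. Hence $h^1(f^*E(-2o))=n+1-\iota=c$, and these spaces form a vector bundle on $\cU$. The connecting map
$$
f^*E(-o)|_o\to H^1(f^*E(-2o))
$$
has kernel $E_u^+\otimes\cO(-o)|_o$. So the set of pairs $(u,y)$ with $u\in\cU_y$ is the zero set of a section of a rank $c$ bundle on $\cU\times_XY$. This proves (1) and the dimension bound in (2).

The image of this zero set in $Y$ is closed. It contains the general fiber of $\pi$, by Corollary~\ref{cor:vmrt} and the description of the tangent spaces in Theorem~\ref{thm:hwang}. So it is all of $Y$, which completes (2).

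In (3), the images of the two sets under $\tau$ meet in $\P^{n-1}$, and $\tau$ is injective.
\end{proof}

By a \emph{class} in $Y$ we mean an equivalence class for chains of lifted lines. Let $\psi\colon Y^0\to Z^0$ be the quotient given by Theorem~\ref{thm:curves}(2). After shrinking, $Z^0$ is smooth and affine and $\psi$ is smooth. On a fiber $C$ of $\psi$ the class $\zeta$ is numerically trivial, while it is ample on the fibers of $\pi$. Hence $\pi|_C$ is finite. Together with Lemma~\ref{lem:polar}(2), this gives
\begin{equation}\label{eq:dimC}
n-2c\le\dim C\le n .
\end{equation}

The next lemma replaces B\'ezout's theorem, both on $X$ and on the fibers of $\psi$. To treat the two cases together, let $V$ be either $X$ or a fiber of $\psi$. For $v\in V$ and $(f,o)\in\cU_v$, we have a curve $f_v\colon\P^1\to V$ through $v$, where $f_v=f$ if $V=X$. We call these the \emph{lines} of $V$. Any two points of $V$ are joined by a chain of lines.

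\begin{definition}
A subset $S\subset V\times_XY$ is \emph{saturated} if, for all $(v,y)\in S$ and $(f,o)\in\cU_v\cap\cU_y$, the image of $(f_v,f_y)\colon\P^1\to V\times_XY$ lies in $S$.
\end{definition}

For $V=X$, the saturated subsets of $Y$ are the unions of classes.

\begin{lemma}\label{lem:meet}
Let $S\subset V\times_XY$ be nonempty and saturated, and let $D\subset V$ be a closed subvariety with $\dim D\ge n-3c$. Then the image of $S$ in $V$ meets $D$.
\end{lemma}

\begin{proof}
Put $D_0=D$, and let $D_{j+1}$ be the union of the lines meeting $D_j$. These are closed sets whose union is $V$. For any $v\in V$, each irreducible component of $\cU_v$ sweeps out a subvariety of dimension at least $n-2c$. Therefore all irreducible components of all $D_j$ have dimension at least $n-3c$.

Choose $(v,y)\in S$ with $v\in D_j$ and $j$ as small as possible. Suppose that $j>0$. Then $v\notin D_{j-1}$, and some line through $v$ meets $D_{j-1}$. Let $\Lambda$ be the subvariety swept out by an irreducible component of $\cU_v$ containing this line. Since $V$ is smooth of dimension at most $n$,
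$$
\dim(\Lambda\cap D_{j-1})\ge(n-2c)+(n-3c)-n=n-5c\ge2c .
$$
A line through $v$ meets $D_{j-1}$ in finitely many points. So the closed subset of $\cU_v$ formed by the lines meeting $D_{j-1}$ has dimension at least $2c$. It meets $\cU_y$ by Lemma~\ref{lem:polar}(3). As $S$ is saturated, it then has a point over $D_{j-1}$. This contradicts the choice of $j$.
\end{proof}

\section{Proof of Theorems~\ref{MT} and \ref{MT2}}

\subsection{The second contraction of $Y$}

\begin{proposition}\label{prop:zeta}
The class $\zeta$ is nef.
\end{proposition}

\begin{proof}
Suppose that $\zeta\cdot\Gamma<0$ for a curve $\Gamma\subset Y$, and fix a fiber $C$ of $\psi$. We first move $\Gamma$ along lifted lines until it lies over $\pi(C)$.

For $y\in\Gamma$, the curves in $\cU_y$ sweep out a subset of $X$ of dimension at least $n-2c$. It meets $\pi(C)$, by Lemma~\ref{lem:meet} with $V=X$ and $S=C$. Consider the projective scheme of tuples $(\tilde f,o,o',w)$, where $\tilde f$ is a lifted line, $o$ and $o'$ are points of its source, $w\in C$, and
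$$
\tilde f(o)\in\Gamma,\qquad \pi(\tilde f(o'))=\pi(w).
$$
We have just seen that it maps onto $\Gamma$. Let $T$ be the normalization of a curve in it which dominates $\Gamma$.

Over $T$ we have a ruled surface mapping to $Y$, with two sections given by $o$ and $o'$. Since $\zeta$ is trivial on the rulings, it has the same degree on both sections, and this degree is negative. Thus $w$ and $\tilde f(o')$ define morphisms $g_0\colon T\to C$ and $g'\colon T\to Y$ over one morphism $h\colon T\to X$, with
$$
\deg g_0^*\zeta=0>\deg g'^*\zeta .
$$
For the corresponding line subbundles $L_0,L'\subset h^*E$, this says that $\deg L'>\deg L_0$.

Some power of $L'\otimes L_0^{-1}$ has a nonzero section. Replacing $T$ by a finite cover on which this section has a root, we obtain a nonzero map $s\colon L_0\to L'$. It vanishes at some point $t_0$.

Let $i\colon L_0\to h^*E$ be the inclusion. For small $\lambda\in\C$, the map $i+\lambda s$ is injective on every fiber, and it defines $g_\lambda\colon T\to Y^0$ over $h$. As $Z^0$ is affine, $\psi\circ g_\lambda$ is constant. Since $g_\lambda(t_0)=g_0(t_0)$, we conclude that $g_\lambda(T)\subset C$.

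At a general $t\in T$, the fibers of $L_0$ and $L'$ are different and $s(t)\ne0$. The points $g_\lambda(t)$ are then infinitely many points of $C$ over $h(t)$. This is impossible, because $\pi|_C$ is finite.
\end{proof}

We have $\rho_Y=2$, so the nef cone of $Y$ is spanned by $H$ and $\zeta$. By \eqref{eq:canonical},
\begin{equation}\label{eq:KY}
-K_Y=(n+1)\zeta+(n+1-2c)H .
\end{equation}
Hence $Y$ is a Fano variety. Let
$$
\varphi\colon Y\to Z
$$
be the contraction of the extremal ray spanned by the lifted lines. Then $\zeta$ is the pull-back of an ample $\Q$-divisor, and every fiber of $\varphi$ is a union of classes.

\begin{lemma}\label{lem:fiber}
A general fiber of $\varphi$ is a fiber of $\psi$. In particular, $\dim Z\le n+2c$.
\end{lemma}

\begin{proof}
A general fiber $C$ of $\varphi$ is irreducible and meets $Y^0$. If it is not a fiber of $\psi$, it contains points $y,y'\in Y^0$ with $\psi(y)\ne\psi(y')$. Take an effective divisor on $Z^0$ containing $\psi(y)$ but not $\psi(y')$, and let $D$ be the closure of its preimage. Then $D$ misses the lifted lines through $y'$, so it has degree zero on every curve in $C$. But $D$ meets $C$ without containing it, a contradiction. The last assertion follows from \eqref{eq:dimC} and $\dim Y=2n$.
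\end{proof}

\subsection{Construction of the embedding}

\begin{proposition}\label{prop:connected}
Let $C_1$ be a general fiber of $\varphi$, and put $Y_1=C_1\times_XY$. Then the morphism $Y_1\to Z$, $(w,y)\mapsto\varphi(y)$, is surjective with connected fibers.
\end{proposition}

\begin{proof}
Note that $Y_1$ is a $\P^n$-bundle over $C_1$, and hence a smooth variety. Surjectivity follows from Lemma~\ref{lem:meet}, with $V=X$, $D=\pi(C_1)$ and $S$ any fiber of $\varphi$. Let $Y_1\to P\to Z$ be the Stein factorization. Choose a dense smooth open set $Z'\subset Z$ over which $P$ is \'etale, $\varphi$ is smooth, and the fibers of $\varphi$ are fibers of $\psi$.

\emph{Step 1. Let $\ell$ be a line in a fiber of $\pi$, let $y\in\ell$ with $z=\varphi(y)\in Z'$, and let $p\in P$ lie over $z$. Then $\varphi|_\ell$ lifts to a morphism $\ell\to P$ sending $y$ to $p$.}

Put $C=\varphi^{-1}(z)$, and pick a second point $y'\in\ell$. By Lemma~\ref{lem:polar}, $\cU_y\cap\cU_{y'}$ has an irreducible component $B$ of dimension at least $n-1-3c$. The lifted lines $f_y$ with $(f,o)\in B$ sweep out a subvariety $D\subset C$ of dimension at least $n-3c$.

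For $(f,o)\in B$, the plane spanned by $y$ and $y'$ is the fiber at $o$ of a subbundle $\cO(1)^2\subset f^*E$. Projectivizing it gives a morphism $\ell\times\P^1\to Y$ over $f$. It restricts to the inclusion on $\ell\times\{o\}$, and to a lifted line on each $\{y''\}\times\P^1$. Since $\varphi$ contracts lifted lines, we obtain for every $d\in D$ a morphism
$$
j_d\colon\ell\to\pi^{-1}(\pi(d))\qquad\text{with}\qquad j_d(y)=d,\quad\varphi\circ j_d=\varphi|_\ell .
$$

The fiber of $Y_1\to P$ over $p$ is a connected component of $C_1\times_XC$. After exchanging the factors, it is a saturated subset of $C\times_XY$. By Lemma~\ref{lem:meet} with $V=C$, it contains a point $(w,d)$ with $w\in C_1$ and $d\in D$. The morphism $\ell\to Y_1$, $y''\mapsto(w,j_d(y''))$, followed by $Y_1\to P$, is the required lift.

\emph{Step 2. The morphism $P\to Z$ is an isomorphism.}

The \'etale cover $\varphi^{-1}(Z')\times_ZP$ of $\varphi^{-1}(Z')$ is connected, because $\varphi$ has connected fibers. By Step~1 it is trivial over $\ell\cap\varphi^{-1}(Z')$ for every line $\ell$ in a fiber of $\pi$. Extend it to a finite morphism $\tilde Y\to Y$ with $\tilde Y$ normal.

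Suppose that the branch locus has a divisorial component $\Delta$. As $\Delta$ misses the general fiber of $\varphi$, it is numerically a positive multiple of $\zeta$. So a general line $\ell$ in a general fiber of $\pi$ meets $\Delta$, and does so transversally at general points of $\Delta$. The monodromy along a small loop in $\ell$ around such a point is nontrivial. This contradicts Step~1.

By purity of the branch locus, $\tilde Y\to Y$ is \'etale. It has degree one since $Y$ is simply connected. Hence $P\to Z$ is finite and birational, and $Z$ is normal.
\end{proof}

\begin{proposition}\label{prop:integral}
The class $H$ is the class of a line bundle, and $\zeta=\varphi^*A$ for an ample line bundle $A$ on $Z$.
\end{proposition}

\begin{proof}
Let $a\colon Y_1\to C_1\subset Y$ and $b\colon Y_1\to Y$ be the projections. Since $\zeta$ is numerically trivial on $C_1$, the integral class $b^*\xi-a^*\xi$ is numerically equivalent to $b^*\zeta$. By \eqref{eq:KY} we have $-K_{C_1}\equiv(n+1-2c)H$, so \eqref{eq:canonical} gives
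$$
-K_{Y_1}\equiv b^*\bigl((n+1)\zeta+(n+1-3c)H\bigr).
$$
This is ample because $b$ is finite. By Propositions~\ref{prop:connected} and \ref{prop:contr}(2), $b^*\xi-a^*\xi$ is the pull-back of a line bundle $A$ on $Z$.

The bundle $\varphi^*A$ has degree zero on lifted lines and degree one on lines in the fibers of $\pi$. Hence $\varphi^*A=\zeta$. Finally, the line bundle $\varphi^*A-\xi$ is trivial on the fibers of $\pi$, so it descends to a line bundle on $X$ of class $H$.
\end{proof}

As $H$ has degree one on $\cM$, it generates $\operatorname{Pic}X$. We write $\cO_X(k)$ for $\cO_X(kH)$.

\begin{theorem}\label{thm:embed}
The line bundle $H$ is very ample, and it embeds $X$ in $\P^m$ with $m\le n+2c$.
\end{theorem}

\begin{proof}
We may take for $E$ the Atiyah extension of $H$. Then $J=E^\vee(1)$ is the jet bundle $J^1(H)$. Put
$$
R_k=H^0(X,S^kJ)=H^0(Y,k\zeta)=H^0(Z,kA).
$$
By Proposition~\ref{prop:connected}, the morphism $Y\times_XY\to Z\times Z$ is surjective with connected general fiber. Since $Z\times Z$ is normal, the direct image of the structure sheaf is $\cO_{Z\times Z}$. The projection formula gives
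$$
H^0(X,J\otimes S^{k-1}J)=R_1\otimes R_{k-1}\qquad(k\ge1).
$$
The multiplication $J\otimes S^{k-1}J\to S^kJ$ is a split surjection. Therefore $R_1\otimes R_{k-1}\to R_k$ is surjective for all $k\ge1$, and $A$ is very ample.

Embed $Z$ in $\P^m$ by $|A|$, so that $m+1=h^0(J)$. Each fiber of $\pi$ maps onto a linear subspace. Any two points of $Z$ lie on one of these subspaces, because $Y\times_XY\to Z\times Z$ is surjective. Hence $Z=\P^m$, and $m\le n+2c$ by Lemma~\ref{lem:fiber}. Moreover $J$ is globally generated, since $\zeta$ is.

Now consider the sequence
$$
0\to\Omega_X(1)\to J\to\cO_X(1)\to0 .
$$
A section of $\Omega_X(1)$ pulls back, on a member of $\cM$, to a section of $\Omega_{\P^1}(1)=\cO(-1)$. So at a general point $x$ it vanishes on $\mathcal C_x$, and it is zero by Corollary~\ref{cor:vmrt}. Consequently every section of $J$ is the jet of its image in $H^0(X,\cO_X(1))$.

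Thus $h^0(H)=m+1$, and the sections of $H$ generate first order jets at every point. The morphism $X\to\P^m$ given by $|H|$ is therefore unramified. As $m<2n$, it is an embedding by Theorem~\ref{thm:proj}(2).
\end{proof}

\subsection{Splitting of nef vector bundles}\label{subsec:split}

\begin{proposition}\label{prop:split}
Let $G$ be a nef vector bundle on $X$ of rank $e\le2c$ with $c_1(G)=gH$ and $g\le c$. Then $G$ is a direct sum of line bundles.
\end{proposition}

\begin{proof}
We use induction on $e$, and may assume that $e\ge2$. We have $2e\le n-2c\le2n-m$. By Theorem~\ref{thm:proj}(4), we can therefore write
$$
c(G)=\prod_{i=1}^e(1+\nu_iH),\qquad\nu_i\in\C .
$$

\emph{Step 1. The $\nu_i$ are nonnegative integers.}

Take a general point $x$, and let $L$ be the hyperplane class of $\cU_x\cong\mathcal C_x\subset\P^{n-1}$. Let $p\colon S\to\cU_x$ be the universal $\P^1$-bundle, $\sigma$ its marked section and $\operatorname{ev}\colon S\to X$ the evaluation. Then $\sigma|_\sigma=-L$ and $\operatorname{ev}^*H=\sigma+L$.

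Since $G$ is nef, $F=p_*(\operatorname{ev}^*G(-\sigma))$ is a vector bundle of rank $g$, and the higher direct image vanishes. As $2g\le n-1-2c$, Theorem~\ref{thm:proj}(4) applied to $\mathcal C_x$ gives $c(F)=\prod_{j=1}^g(1+\lambda_jL)$ with $\lambda_j\in\C$.

For an integer $k\ge0$, the bundle $p_*\cO(k\sigma)$ has a filtration with quotients $\cO(-jL)$, $0\le j\le k$. By the Grothendieck--Riemann--Roch theorem,
$$
(1-\exp(-L))\cdot p_*\bigl(\exp(k\sigma)\operatorname{td}(T_p)\bigr)=1-\exp(-(k+1)L).
$$
Both sides are polynomial in $k$, so the identity holds for all $k\in\C$. Applying Grothendieck--Riemann--Roch to $\operatorname{ev}^*G(-\sigma)$, and using the identity with $k=\nu_i-1$, we find
$$
(1-\exp(-L))\sum_{j=1}^g\exp(\lambda_jL)=\sum_{i=1}^e\bigl(\exp(\nu_iL)-1\bigr).
$$
We have $L^k\ne0$ for $k\le e+g$, because $e+g\le3c\le\dim\mathcal C_x$. So the two lists of $e+g$ numbers
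$$
(\lambda_1,\dots,\lambda_g,0,\dots,0)\qquad\text{and}\qquad(\lambda_1-1,\dots,\lambda_g-1,\nu_1,\dots,\nu_e)
$$
have the same power sums up to degree $e+g$. They therefore agree up to order.

Reducing modulo $\Z$ and cancelling the $\lambda_j$, we see that every $\nu_i$ is an integer. If the least integer in the lists were negative, it would equal some $\lambda_j$, and $\lambda_j-1$ would be a smaller one. Hence $\nu_i\ge0$.

\emph{Step 2. We may assume that some $\nu_i$ is zero.}

Let $\eta$ be the tautological class of $W=\bP(G^\vee)$. It is nef, and $-K_W=e\eta+(\iota-g)H$ is ample. Let $\mu\ge0$ be the largest number such that $\eta-\mu H$ is nef. This class supports the extremal ray of $W$ which is not contracted over $X$. That ray has length at least $\iota-g\ge n+1-2c$.

By Proposition~\ref{prop:contr}(1), its contraction sends a subvariety $W'$ of dimension at least $n-2c\ge e$ to a point. On $W'$ we have $\eta\equiv\mu H$, and $H$ is ample. Intersecting the relation $\prod(\eta-\nu_iH)=0$ with $H^{\dim W'-e}\cdot W'$ gives $\prod(\mu-\nu_i)=0$. So $\mu$ is one of the integers $\nu_i$. We replace $G$ by $G(-\mu)$, which is nef and again satisfies the assumptions.

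\emph{Step 3. Splitting.}

We now have $0\le\nu_i\le g<\iota$. Kodaira vanishing gives $\chi(\cO_X)=1$ and $\chi(\cO_X(-k))=0$ for $0<k<\iota$. By Riemann--Roch,
$$
\chi(G^\vee)=\sum_i\chi(\cO_X(-\nu_i))\ge1 .
$$
On the other hand, $G^\vee\cong\omega_X\otimes\bigwedge^{e-1}G\otimes\cO_X(\iota-g)$. Thus $H^i(G^\vee)=0$ for $i\ge2$ by Proposition~\ref{prop:nef}(2), and so $H^0(G^\vee)\ne0$. Proposition~\ref{prop:nef}(1) yields an exact sequence
$$
0\to G'\to G\to\cO_X\to0
$$
with $G'$ nef. By induction $G'$ is a sum of line bundles. The sequence splits, because $H^1(\cO_X(k))=0$ for every $k$ by Kodaira vanishing.
\end{proof}

\subsection{Conclusions}

\begin{proof}[Proof of Theorem~\ref{MT2}]
Embed $X$ in $\P^m$ by Theorem~\ref{thm:embed}. The members of $\cM$ have $H$-degree one, so they are lines. Let $I$ be the ideal sheaf of $X$ and $N$ its normal bundle, of rank $e=m-n\le2c$. The bundle $N(-1)$ is globally generated, and
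$$
c_1(N(-1))=(m+1-\iota-e)H=cH .
$$
By Proposition~\ref{prop:split}, $N\cong\bigoplus_{i=1}^e\cO_X(d_i)$ with $\sum(d_i-1)=c$.

The $i$-th summand gives a section of $(I/I^2)(d_i)$. Each $I^j/I^{j+1}\cong S^jN^\vee$ is a sum of line bundles, so none of its twists has first cohomology. Hence the section lifts compatibly to all $(I/I^j)(d_i)$. By Theorem~\ref{thm:proj}(5), it comes from a form $F_i$ of degree $d_i$ vanishing on $X$.

The forms $F_1,\dots,F_e$ generate $I/I^2$, and so they generate $I$ near $X$. Thus $X$ is a connected component of their zero scheme. This scheme is connected, since it is cut out by $e<m$ hypersurfaces in $\P^m$. It is therefore equal to $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT}]
Clearly (1) implies (2). Assume (2), and put $c=r-1$. A smooth projective variety with strictly nef $\bigwedge^rT_X$ is rationally connected \cite[Theorem~1.2]{LOY}. By Lemmas~\ref{lem:degree} and \ref{lem:rho}, $X$ is a Fano variety of pseudoindex $n+1-c$, and all rational curves of this degree are line-like. Theorem~\ref{MT2} gives (3).

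Assume (3). Then $-K_X=\cO_X(n+2-r)$, and
$$
\textstyle\bigwedge^rT_X\cong\Omega_X^{n-r}(n-r+1)\otimes\cO_X(1).
$$
The first factor is a quotient of the restriction of the globally generated bundle $\Omega_{\P^{n+e}}^{n-r}(n-r+1)$. So $\bigwedge^rT_X$ is ample. By \cite{Mo}, a Fano $n$-fold is covered by rational curves of degree at most $n+1$. Here their degree is a multiple of $n+2-r>(n+1)/2$, so it equals $n+2-r$. This proves (1).
\end{proof}

\section{Special varieties}

\subsection{Fano varieties of large index}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
As in the preceding proof, $X$ is covered by rational curves of $H$-degree one. Its pseudoindex is thus $n+1-c$. We have seen that (4) implies (1), and clearly (4) implies (3). If $H$ is very ample, then $J^1(H)$ is globally generated, so (3) implies (2).

By Theorem~\ref{MT2}, it remains to show that each of (1) and (2) makes every rational curve $f$ of $H$-degree one line-like. For (1) this is Lemma~\ref{lem:degree}. Assume (2), and let $E=J^1(H)^\vee\otimes H$ be the Atiyah extension. All summands of $f^*E$ have degree at most one. The differential of $f$ induces an injection of sheaves $\cO(1)^2\to f^*E$, which must then be the inclusion of a direct summand. So $f$ is an immersion, and $N_f\cong f^*E/\cO(1)^2$ has summands of degree at most one. Hence $f^*T_X\cong\cO(2)\oplus N_f$.
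\end{proof}

\subsection{Examples}

\begin{example}\label{ex:grass}
The Grassmannian of two-dimensional subspaces of $\C^{c+3}$ has dimension $n=2c+2$ and pseudoindex $n+1-c$. It is covered by lines, and $\bigwedge^{c+1}T_X$ is ample by the argument in the proof of Theorem~\ref{MT}. For $c\ge2$ it is not a complete intersection. The ten-dimensional spinor variety is a further example, with $c=3$. So the constant $7$ in Theorems~\ref{MT} and \ref{MT2} cannot be replaced by $3$, and no bound of smaller order than linear is possible.
\end{example}

\begin{example}\label{ex:double}
Let $X\to\P^n$ be a double cover branched along a smooth hypersurface of degree $2c$, with $c\ge2$ and $n\ge7c$. Then $-K_X=(n+1-c)H$, where $H$ is the pull-back of the hyperplane class, and $H$ is not very ample. If a rational curve of $H$-degree one is not contained in the ramification divisor, its normal bundle is a subsheaf of $\cO(1)^{n-1}$, so the curve is line-like. Thus in Theorem~\ref{MT2} it is not enough that all members through a general point be line-like.
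\end{example}

Finally we return to the nefness condition of \cite{CP92,Wa1}. If $\bigwedge^rT_X$ is nef and $r\le n-2$, the computation in Lemma~\ref{lem:degree} shows that non-free rational curves have degree at least $n+1-r$, and that those of this degree are line-like. It says nothing about free curves, which could have a second summand of degree at least two. For $n\ge7r$, this is the only obstacle to deducing a positive answer to the following from Theorem~\ref{MT2}:

\begin{problem}\label{prob}
Let $X$ be a smooth Fano $n$-fold with nef $\bigwedge^rT_X$ and pseudoindex $n+1-r$, covered by rational curves of this degree. If $n\ge7r$, must $X$ be a complete intersection in a projective space?
\end{problem}

\begin{thebibliography}{CMSB}

\bibitem[APW]{APW} V.~Ancona, T.~Peternell and J.~A.~Wi\'sniewski, \emph{Fano bundles and splitting theorems on projective spaces and quadrics}, Pacific J. Math. 163 (1994).

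\bibitem[AW]{AW} M.~Andreatta and J.~A.~Wi\'sniewski, \emph{On manifolds whose tangent bundle contains an ample subbundle}, Invent. Math. 146 (2001).

\bibitem[AC]{AC} C.~Araujo and A.-M.~Castravet, \emph{Polarized minimal families of rational curves and higher Fano manifolds}, Amer. J. Math. 134 (2012).

\bibitem[BV]{BV} W.~Barth and A.~Van de Ven, \emph{A decomposability criterion for algebraic 2-bundles on projective spaces}, Invent. Math. 25 (1974).

\bibitem[CP91]{CP91} F.~Campana and T.~Peternell, \emph{Projective manifolds whose tangent bundles are numerically effective}, Math. Ann. 289 (1991).

\bibitem[CP92]{CP92} F.~Campana and T.~Peternell, \emph{On the second exterior power of tangent bundles of threefolds}, Compositio Math. 83 (1992).

\bibitem[CMSB]{CMSB} K.~Cho, Y.~Miyaoka and N.~I.~Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002).

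\bibitem[CS]{CS} K.~Cho and E.~Sato, \emph{Smooth projective varieties with the ample vector bundle $\bigwedge^2T_X$ in any characteristic}, J. Math. Kyoto Univ. 35 (1995).

\bibitem[DH]{DH} T.~Dedieu and A.~H\"oring, \emph{Numerical characterisation of quadrics}, Algebr. Geom. 4 (2017).

\bibitem[Deg]{Deg} \emph{On projective varieties of degree less than their dimension}, preprint, arXiv:2612.15357.

\bibitem[Fa]{Fa} G.~Faltings, \emph{Ein Kriterium f\"ur vollst\"andige Durchschnitte}, Invent. Math. 62 (1981).

\bibitem[FH]{FH} W.~Fulton and J.~Hansen, \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. 110 (1979).

\bibitem[FP]{FP} W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem[Ga]{Ga} C.~Gachet, \emph{Positivity of higher exterior powers of the tangent bundle}, arXiv:2207.10854.

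\bibitem[HM]{HM} H.~Hironaka and H.~Matsumura, \emph{Formal functions and formal embeddings}, J. Math. Soc. Japan 20 (1968).

\bibitem[Hw]{Hw} J.-M.~Hwang, \emph{Geometry of minimal rational curves on Fano manifolds}, ICTP Lect. Notes 6 (2001).

\bibitem[IR]{IR} P.~Ionescu and F.~Russo, \emph{Manifolds covered by lines and the Hartshorne Conjecture for quadratic manifolds}, Amer. J. Math. 135 (2013).

\bibitem[JL]{JL} T.~Jiang and J.~Li, \emph{Homogeneity of convex rationally connected varieties}, preprint, arXiv:2612.40929.

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[LOY]{LOY} D.~Li, W.~Ou and X.~Yang, \emph{On projective varieties with strictly nef tangent bundles}, J. Math. Pures Appl. 128 (2019).

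\bibitem[Mi]{Mi} Y.~Miyaoka, \emph{Numerical characterisations of hyperquadrics}, Adv. Stud. Pure Math. 42 (2004).

\bibitem[Mo]{Mo} S.~Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979).

\bibitem[MOS]{MOS} R.~Mu\~noz, G.~Occhetta and L.~E.~Sol\'a Conde, \emph{On rank 2 vector bundles on Fano manifolds}, arXiv:1104.1490.

\bibitem[Wa1]{Wa1} K.~Watanabe, \emph{Positivity of the second exterior power of the tangent bundles}, arXiv:2011.01427.

\bibitem[Wa2]{Wa2} K.~Watanabe, \emph{Positivity of the exterior power of the tangent bundles}, arXiv:2208.06735.

\bibitem[Wi]{Wi} J.~A.~Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. 417 (1991).

\bibitem[Za]{Za} F.~L.~Zak, \emph{Tangents and secants of algebraic varieties}, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
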